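\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}

\title{Type II singularities of the Ricci flow that are not modeled on steady solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
In every dimension $n\ge 49$ we construct a Ricci flow on a closed manifold with a Type II singularity at which no blow-up limit along points of maximal curvature is a Ricci soliton. The limits are eternal flows whose curvature tends to zero as $t\to\pm\infty$. Thus Hamilton's Type II singularity models need not be steady solitons. We also show that the optimal volume growth bound $r^{\frac{n+1}{2}}$, proved in \cite{BCMZ21} for noncollapsed steady solitons, holds for every Type II singularity model.
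\end{abstract}

\section{Introduction}

Much of the theory of Ricci flow singularities rests on the expectation that singularity models are self-similar. Let $(M^n,g_t)_{t\in[0,T)}$ be a Ricci flow on a closed manifold that becomes singular at $T<\infty$. The singularity is of \emph{Type I} if $(T-t)|{\Rm}|$ is bounded, and of \emph{Type II} otherwise. Type I singularities have nonflat shrinking solitons as blow-up limits \cite{Na10,EMT11}. In the Type II case, Hamilton \cite[\S 16]{Ha95} lets $T_i\nearrow T$ and rescales by the curvature at points $(x_i,t_i)$ that maximize $(T_i-t)|{\Rm}|$ on $M\times[0,T_i]$. By Perelman's noncollapsing theorem \cite{Per02}, a subsequence converges to a complete nonflat flow with bounded curvature, defined for all $t\in\R$. We call such a limit a \emph{Type II singularity model}. Note that $x_i$ is a maximum point of $|{\Rm}|(\cdot,t_i)$.

Recall that $(M,g,f)$ is a \emph{steady gradient Ricci soliton} if $\Ric=\nabla^2f$. It generates an eternal flow that moves by diffeomorphisms. Ricci-flat metrics are the case of constant $f$. It is a long-standing question whether every Type II singularity model is a steady soliton.

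The evidence has been in favor. Hamilton \cite{Ha93} proved that a simply connected eternal flow with positive curvature operator, whose scalar curvature attains its maximum, is a steady soliton, and Cao \cite{Cao97} proved a K\"ahler analogue. In dimension $3$ the only Type II model is the Bryant soliton \cite{Br20}. Known Type II singularities include degenerate neckpinches \cite{GZ08,AIK15}, the Eguchi--Hanson singularities of Appleton \cite{Ap23}, and the singularities modeled on Ricci-flat cones of Stolarski \cite{St24}; see also the examples with bounded scalar curvature in \cite{OAI26}. To our knowledge, every Type II model identified so far is a steady soliton. Choi and Haslhofer \cite{CH21} discuss the possibility of non-solitonic limits for flows through singularities in dimension $3$, but these would be compact ancient flows and not eternal ones.

The question is a main reason for studying noncollapsed steady solitons. For instance, Bamler, Chan, Ma and Zhang \cite{BCMZ21} proved that a steady soliton arising as a singularity model has volume growth at least $r^{\frac{n+1}{2}}$. Our main theorem shows that in high dimensions steady solitons do not exhaust the Type II models.

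\begin{Theorem}\label{thm:main}
For every $n\ge 49$ there is a Ricci flow $(M^n,g_t)_{t\in[0,T)}$ on a closed manifold with the following properties.
\begin{enumerate}[(1)]
\item The flow has a Type II singularity at $T$. More precisely, for some $C<\infty$,
\[
C^{-1}(T-t)^{-12/7}\le\max_M|{\Rm}|(\cdot,t)\le C(T-t)^{-12/7}.
\]
\item Let $t_i\nearrow T$ and $x_i\in M$ satisfy $Q_i:=|{\Rm}|(x_i,t_i)\ge c\max_M|{\Rm}|(\cdot,t_i)$ for some $c>0$. Then a subsequence of $(M,Q_ig_{t_i+t/Q_i},x_i)$ converges smoothly to a complete Ricci flow $(g^\infty_t)_{t\in\R}$, and every such limit satisfies, for some $C'<\infty$,
\begin{equation}\label{eq:decay}
C'^{-1}(1+|t|)^{-1/8}\le \sup|{\Rm}_{g^\infty_t}|\le C'(1+|t|)^{-1/8}\quad\text{for all }t\in\R .
\end{equation}
\end{enumerate}
No two time slices of such a limit are homothetic. In particular, no Type II singularity model of this flow is a Ricci soliton or a breather.
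\end{Theorem}

One may therefore ask which properties of steady solitons hold for all Type II models. The volume estimate of \cite{BCMZ21} is one of them. We write $\mathcal N$ for the pointed Nash entropy \cite{Bam20}, which is bounded below on every singularity model.

\begin{Theorem}\label{thm:volume}
Let $(M^n,g_t)_{t\in\R}$ be a complete Ricci flow with $|{\Rm}|\le1$ and $\mathcal N_{x,t}(\tau)\ge-\Lambda$ for all $x,t,\tau$. Then for every $o\in M$,
\[
|B_{g_0}(o,r)|_{g_0}\ge c(n,\Lambda)\,r^{\frac{n+1}{2}}\quad\text{for all }r\ge\bar r(n,\Lambda).
\]
\end{Theorem}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item Theorem \ref{thm:main} concerns points whose curvature is comparable to the maximum. It does not exclude steady solitons as blow-up limits at points of much smaller curvature.
\item By \eqref{eq:decay} the limits are not Ricci-flat at any time, so they have positive scalar curvature. Hence the maximum of the scalar curvature also blows up at the rate $(T-t)^{-12/7}$.
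\item The dimension $49$ and the exponents are chosen to keep the analysis simple. We make no claim in dimensions $4\le n\le48$. The exponent in Theorem \ref{thm:volume} is attained by the Bryant soliton.
\item Forming a singularity by prescribing a decaying mode of a cone goes back to Vel\'azquez \cite{Ve94}, and to \cite{St24} for the Ricci flow. Fibering a manifold by smoothings of a Calabi--Yau cone is the idea behind the metrics of \cite{Li19,CR21,Sz19}. Proving weighted estimates through Liouville theorems follows \cite{BK17}. The new mechanism here is a complex smoothing parameter that narrowly misses zero along a fast-moving curve in space-time.
\end{enumerate}

\section{Proofs}

We first describe the idea. We use a Calabi--Yau cone $\cC$ whose smoothings are parametrized by $a\in\mathbb C^*$ and have size $\lambda=|a|^{1/16}$. We let $a$ depend on time $t<0$ and on one more space variable $y$. The linearized flow on $\R\times\cC$ places no restriction on the Taylor coefficients of $a(y,t)$, and we take essentially
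\[
a=(y^{14}-t)^{12}\,(y^{14}+t+\ii\eta y^{24}),\qquad \eta\gg1 .
\]
At each time, $|a|$ is smallest near the curve $y^{14}=-t$. There the smoothing shrinks to size $\lambda\sim|y|^{12}$ and expands again, on the time scale $|y|^{24}\sim\lambda^2$. So this motion survives the blow-up. The curve moves with speed $|y|^{-13}\gg\lambda^{-1}$, so in the limit the motion takes place for all $y$ at once, and is not a traveling wave.

Sections 2.1 and 2.2 treat the model spaces. In Section 2.3 we build an approximate flow. In Sections 2.4--2.6 we correct it to an exact flow by adding small terms.

\subsection{The cone and its smoothing}

Let $F=x_0^{10}+\dots+x_{24}^{10}$ on $\mathbb C^{25}$. The tenth roots of unity act freely on $\tilde\cC=\{F=0\}\setminus\{0\}$ and on $\tilde Y=\{F=1\}$. The quotients $\cC$ and $Y$ have real dimension $48$. The projective hypersurface $\{F=0\}$ is Fano of index $15$ and is K\"ahler--Einstein \cite{Ti00,AGP06}. The Calabi ansatz \cite[\S1.3.3]{CH13} gives a Ricci-flat K\"ahler cone metric $g_\cC$ with radius $r\asymp|x|^{5/8}$. The fields $r\partial_r$ and $\xi=J(r\partial_r)$ generate $x\mapsto e^{8s/5}x$ and $x\mapsto e^{8\ii s/5}x$. The parallel holomorphic volume form $\Omega$ of $\tilde\cC$ satisfies $\mathcal L_\xi\Omega=24\ii\,\Omega$.

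A tensor $S$ on the cone has \emph{order} $\gamma$ if $\nabla_{r\partial_r}S=\gamma S$, and \emph{charge} $q$ if $\mathcal L_\xi S=\ii qS$. Tensors on the quotient $\cC$ have charges in $16\mathbb Z$. The notation $O(r^\gamma)$ includes the corresponding bounds on all derivatives.

Let $L$ be the Lichnerowicz Laplacian, with the sign for which $L=\nabla^*\nabla-2\mathring{\Rm}$ on symmetric $2$-tensors of a Ricci-flat metric. On the cone, $L$ and $\nabla^*\nabla$ have the form $-\partial_r^2-47r^{-1}\partial_r+r^{-2}\mathcal A$. An eigensection of the link operator $\mathcal A$ with eigenvalue $\nu^2-23^2$ gives solutions of orders $-23\pm\nu$, called \emph{indicial roots}. The operator $\nabla^*\nabla$ has no roots in $(-46,0)$.

We use the following facts from \cite{LM85}. On an asymptotically conical manifold, these operators are Fredholm from the H\"older space of growth $r^\gamma$ to that of growth $r^{\gamma-2}$ whenever $\gamma$ is not a root. On a root-free interval containing $-23$, the index is zero and the kernel does not depend on $\gamma$.

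\begin{Lemma}\label{lem:Y}
There is a complete nonflat Ricci-flat K\"ahler metric $g_Y$ on $Y$, whose K\"ahler form has a primitive of size $O(r)$, and an identification of the ends of $Y$ and $\cC$ such that
\[
g_Y=g_\cC+\Re k+O(r^{-32}).
\]
Here $k$ is a complex symmetric $2$-tensor of order $-16$ and charge $-16$. It is trace-free and divergence-free, and satisfies $Lk=0$ and $k(\partial_r,\cdot)=0$.
\end{Lemma}

\begin{proof}
Map a large $x\in\tilde\cC$ to the nearest point of $\tilde Y$ on the line $x+\mathbb C\,\overline{\nabla F(x)}$. This map is equivariant and has the form $x+\overline{\nabla F}/|\nabla F|^2+O(|x|^{-19})$. Call a tensor \emph{admissible} if it equals $\Re S+O(r^{-32})$ with $S$ of order and charge $-16$. The vector field $\overline{\nabla F}/|\nabla F|^2$ has weight $-10$ under $\mathbb C^*$. So the complex structure and the Calabi--Yau volume form of $\tilde Y$ differ from those of the cone by admissible tensors. Hence the Ricci potential of $\ii\partial\bar\partial(r^2/2)$ on the end of $Y$ is admissible.

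Since $-14$ is not a root of the Laplacian, we can add to $r^2/2$ the real part of a function of order $-14$ and charge $-16$ so that the Ricci potential becomes $O(r^{-32})$. A regularized maximum with $\log(1+|x|^2)+{\rm const}$ extends the result to a strictly plurisubharmonic function on $Y$.

By \cite[Theorem 2.1]{CH13}, on an asymptotically conical K\"ahler manifold of complex dimension $m$, the equation $(\omega_0+\ii\partial\bar\partial v)^m=e^f\omega_0^m$ with $f=O(r^\gamma)$ and $-2m<\gamma<-2$ has a unique solution $v=O(r^{\gamma+2})$. With $\gamma=-32$ this gives $g_Y$, and $g_Y-g_\cC$ is admissible. The metric is not flat, since $\tilde Y$ is simply connected and not contractible.

The leading term $k$ solves the linearized Einstein equation. Solve $\nabla^*\nabla V=\operatorname{div}k-\frac12\dd\operatorname{tr}k$ with $V$ of order $-15$ and charge $-16$, and compose the identification with the time-one flow of $\Re V$. This replaces $k$ by $k+\mathcal L_Vg_\cC$, and we obtain $\operatorname{div}k=\frac12\dd\operatorname{tr}k$ and $Lk=0$. Then $\operatorname{tr}k$ is harmonic of order $-16$, so it vanishes, and $\operatorname{div}k=0$. Finally $k(r\partial_r,\cdot)$ is a harmonic $1$-form of order $-15$, so it vanishes too.
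\end{proof}

After scaling, we assume that the identification is defined on $\{r\ge1/4\}$. Fix a smooth function $\varrho\ge1/2$ on $Y$ with $\varrho=r$ on $\{r\ge1\}$ and $\varrho<1$ elsewhere. In the next lemma, $L$ acts on symmetric $2$-tensors on $\R\times\cC$ or $\R\times Y$ that do not depend on $y\in\R$.

\begin{Lemma}\label{lem:gap}
\begin{enumerate}[(a)]
\item On $\cC$ we always have $\nu\ge7$. In particular, $L$ has no roots in $(-30,-16)$.
\item On $Y$, the operator $L$ is an isomorphism from growth $\varrho^\gamma$ to growth $\varrho^{\gamma-2}$ for $-30<\gamma<-16$.
\item If $h/\varrho$ and $\nabla h$ are in $L^2(Y)$, then
\[
Q(h):=\int_Y|\nabla h|^2-2\langle\mathring{\Rm}\,h,h\rangle\ge c\int_Y\varrho^{-2}|h|^2 .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
On the components $h(\partial_y,\cdot)$ we have $L=\nabla^*\nabla$. The rest of $h$ splits into two parts. The $J$-invariant part corresponds to a real $(1,1)$-form. The other part is the real part of a tensor of type $(0,2)$. Raising an index turns this tensor into a $T^{1,0}$-valued $(0,1)$-form $\varphi$, and contracting with the holomorphic volume form gives a $(23,1)$-form on the cover. These correspondences are parallel and turn $L$ into the Hodge Laplacian; see \cite{DWW05}. In particular $Q\ge0$.

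(a) Let $\alpha$ be a compactly supported form on $\tilde\cC$, and write $\|D\alpha\|^2=\|\dd\alpha\|^2+\|\dd^*\alpha\|^2$ for $L^2$ norms. For a vector field $V$ with $|V|=r$, Cartan's formula gives
\[
\int r^{-2}\langle\mathcal L_V\alpha,\alpha\rangle=\int r^{-2}\big(\langle \dd\alpha,V^\flat\wedge\alpha\rangle+\langle\iota_V\alpha,\dd^*\alpha\rangle\big)+2\int r^{-3}\langle\iota_V\alpha,\iota_{\partial_r}\alpha\rangle .
\]
The first term on the right is at most $\|D\alpha\|\,\|\alpha/r\|$ in absolute value.

For a real $2$-form take $V=r\partial_r$. The left side is $-21\|\alpha/r\|^2$ and the last term is at most $2\|\alpha/r\|^2$. So $\|D\alpha\|\ge19\|\alpha/r\|$.

For the $(23,1)$-form take $V=\xi$. The last term is now at most $\|\alpha/r\|^2$ in absolute value, because $2|\langle\iota_{e_1}\alpha,\iota_{e_2}\alpha\rangle|\le|\alpha|^2$ for orthonormal $e_1,e_2$. The charges of $\alpha$ lie in $24+16\mathbb Z$, so they have absolute value at least $8$. Treating each charge separately gives $\|D\alpha\|\ge7\|\alpha/r\|$.

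For a link eigensection multiplied by functions of $r$, the infimum of $\|D\alpha\|^2/\|\alpha/r\|^2$ is $\nu^2$. This proves (a).

(b) It suffices to show that $Lh=0$ and $h=O(r^{-29})$ imply $h=0$. The components $h(\partial_y,\cdot)$ vanish by the maximum principle. The two associated forms are closed and coclosed, by integration by parts.

For the $2$-form $\alpha$ we use the argument of \cite{CX01}. If the K\"ahler form is $\omega_Y=\dd\vartheta$ with $\vartheta=O(r)$, then $\alpha\wedge\omega_Y=\dd(\alpha\wedge\vartheta)$ is coclosed. Integrating by parts shows that it vanishes. So $\alpha=0$.

For the other part we work on $\tilde Y$, where $\bar\partial\varphi=\bar\partial^*\varphi=0$. The $(0,1)$-forms $\varphi(x_j)$ are $\bar\partial$-closed and are $O(r^{3/5-29})$. Solve $\bar\partial^*\bar\partial v_j=\bar\partial^*(\varphi(x_j))$ with $v_j=O(r^{8/5-29})$. Then $\bar\partial v_j-\varphi(x_j)$ is a decaying harmonic $1$-form, so it vanishes by Bochner's formula. Since $\varphi$ takes values in $T\tilde Y$, the function $\sum x_j^9v_j$ is holomorphic. It is $O(r^{-13})$, so it vanishes. Therefore $V=\sum v_j\partial_{x_j}$ is tangent to $\tilde Y$. It satisfies $\bar\partial V=\varphi$ and $V=O(r^{-28})$. Thus $\int|\varphi|^2=\int\langle V,\bar\partial^*\varphi\rangle=0$.

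(c) Otherwise there are $h_j$ with $\|h_j/\varrho\|_2=1$ and $Q(h_j)\to0$. Since $|{\Rm}|\le C\varrho^{-2}$, the gradients $\nabla h_j$ are bounded in $L^2$. Since $Q\ge0$, a weak limit solves $Lh=0$. It is $O(r^{-23})$ by interior estimates, and so it is zero by (b). Hence $h_j\to0$ in $L^2_{\rm loc}$, and we may cut off $h_j$ to be supported in any given neighborhood of infinity. But on the cone, (a) and $|{\Rm}|\le Cr^{-2}$ give $Q(h)\ge c(\|\nabla h\|_2^2+\|h/r\|_2^2)$, and this persists far out on $Y$. This is a contradiction.
\end{proof}

\subsection{The linearized flow on the model spaces}

Put $\Box=\partial_t-\partial_y^2$. On $\R\times\cC\times(-\infty,0]$ put $d^2=y^2+|t|+r^2$. Let $\mathcal I$ be the discrete set of numbers $\gamma+j$, where $\gamma\ge-16$ is a root of $L$ and $j\ge0$ is an integer.

\begin{Lemma}\label{lem:model}
Let $24<\delta<26$, and let $h$ solve $\Box h+Lh=0$.
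\begin{enumerate}[(a)]
\item Suppose that $h$ is defined for all $t\le0$, either on $\R\times Y$ with $|h|\le\varrho^{-\delta}$, or on $\R\times\cC$ with $|h|\le r^{-\delta}$. Then $h=0$.
\item Let $\beta>0$ with $\beta-\delta\notin\mathcal I$. There are $C,c>0$ with the following property. If $h$ is defined on $\{d<1/2\}$ and $|h|\le r^{-\delta}$, then there is a solution $p$ on $\R\times\cC\times(-\infty,0]$ with
\[
|p|\le Cr^{-16}(1+d)^{\beta-\delta+16-c},\qquad\text{and}\qquad |h-p|\le Cd^{\beta+c}r^{-\delta}\ \text{ on }\{d\le1/8\}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
On $\R\times Y$, the function $e(y,t)=\int_Y|h|^2$ is bounded, and $\Box e\le-c\int_Y\varrho^{-2}|h|^2$ by Lemma \ref{lem:gap}(c). For all $R\ge1$ we have $e\le R^2\int_Y\varrho^{-2}|h|^2+CR^{48-2\delta}$. Optimizing in $R$ gives $\Box e\le-ce^K$ for some $K>1$. Comparison with the ordinary differential equation, started at times tending to $-\infty$, gives $e=0$.

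On the cone, let $V(r,y,t)$ be $r^{16}$ times the $L^2$ norm of $h(r,\cdot,y,t)$ over the unit link. Since $\mathcal A\ge7^2-23^2=-16\cdot30$, we have weakly
\[
\Box V\le V_{rr}+15r^{-1}V_r .
\]
So $V$ is a subsolution of the heat equation on $\R\times(\R^{16}\setminus\{0\})$. If $h=o(r^{-30})$ as $r\to0$, then $V=o(r^{-14})$, and $V$ extends as a subsolution across $r=0$. This applies here, since $V\le Cr^{16-\delta}$. The mean value inequality on large parabolic balls proves (a).

In (b), the mean value inequality and interior estimates give $|h|\le Cr^{-16}$ on a smaller region. Then $\partial_yh$ and $\partial_th$ are solutions of size $O(r^{-18})$, so the same argument applies to them. By induction, all $(y,t)$-derivatives of $h$ are $O(r^{-16})$ on $\{d\le1/4\}$.

Let $r^{\gamma_j}k_j$ be the homogeneous solutions of $L$ with $\gamma_j\ge-16$. For $l\ge0$, the tensor $r^{\gamma_j+2l}k_j$ is a multiple of $L(r^{\gamma_j+2l+2}k_j)$. We apply separation of variables repeatedly to $Lh=-\Box h$ and to its $(y,t)$-derivatives, gaining two powers of $r$ each time. This gives, for every $\gamma\notin\mathcal I$,
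\[
h=\sum_{\gamma_j+2l<\gamma}c_{jl}(y,t)\,r^{\gamma_j+2l}k_j+O(r^\gamma),
\]
with uniform bounds on the derivatives of the $c_{jl}$. Expanding the $c_{jl}$ at the origin yields an asymptotic expansion of $h$ in parabolically homogeneous terms with degrees in $\mathcal I$. The part of each degree solves the equation, by scaling, and the part of degree $\gamma$ is bounded by $Cr^{-16}d^{\gamma+16}$. Take $p$ to be the sum of the parts of degree less than $\beta-\delta$.
\end{proof}

\subsection{The approximate flow}

From now on $\eta$ is large and $\eps=1/\eta$. Constants $C,c$ are independent of $\eta$, and $o(1)$ denotes a quantity that tends to zero uniformly as $\eta\to\infty$. Time ranges over $[-T,0)$, where $T=T(\eta)\le\eps^{15}$ is fixed in Lemma \ref{lem:h0}, and $\tau=-t$. Fix a cutoff function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

\medskip
\noindent\emph{The fibers.} Let $\zeta(r)$ be zero for $r\le1/2$, positive for $r>1/2$, and $1$ for $r\ge1$. Let $\phi_s$ and $\psi_s$ be the flows of $\zeta r\partial_r$ and $\zeta\xi$ on $Y$. For $a=\lambda^{16}e^{16\ii\vartheta}$ with $0<\lambda\le1$ and $0\le\vartheta\le\pi/16$, put
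\[
g_a=\lambda^2\phi_{-\log\lambda}^*\psi_{-\vartheta}^*g_Y,\qquad\rho=\lambda\,\varrho\circ\phi_{-\log\lambda}.
\]
We now identify $\{\zeta>0\}$ with the whole cone $\cC$, by the identification that agrees with the old one on $\{r\ge1\}$ and turns $\phi_s$ into dilation. We write $r$ for the new radius and $\varrho$ for $\rho/\lambda$. On $\{\varrho\ge1\}$ we then have $\rho=r$ and
\[
g_a=g_\cC+\Re(ak)+v_a,\qquad v_a=O(\varrho^{-32}).
\]
Derivatives with respect to $\log\lambda$ and $\vartheta$ act by Lie derivatives along $\zeta r\partial_r$ and $\zeta\xi$ and by constant factors. So they preserve the size of $g_a$, $\rho$ and $v_a$, measured at scale $\rho$.

\medskip
\noindent\emph{The parameter.} For $y\in S^1=\R/\pi\eps\mathbb Z$ put $\hat y=\eps\sin(y/\eps)$, $z=\hat y^{14}$, and
\begin{gather*}
D=z+\tau,\qquad w=z-\tau+\ii\eta\hat y^{24},\qquad a=D^{12}w,\\
\ell=|w|^{1/2},\qquad \mu=|w|/D^{12/7},\qquad\sigma=D+\rho^2,\qquad\omega=\sigma^{6/7}/\rho .
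\end{gather*}
The length $\ell$ is the parabolic scale on which $a$ varies, and powers of $\omega$ will measure the errors. Considering the cases $z\ge\tau/2$ and $z\le\tau/2$, we find
\begin{equation}\label{eq:scales}
c\eta\le\mu\le2D^{-5/7},\qquad\lambda=D^{6/7}\mu^{1/16},\qquad\ell=D^{6/7}\mu^{1/2}\le(2D)^{1/2}.
\end{equation}
We only use the region $\rho\le C\eps^7$. There $\lambda/\ell=\mu^{-7/16}=o(1)$ and $c\sigma^{5/14}\le\omega=o(1)$. Each $f\in\{D,w\}$ satisfies $|\partial_y^i\partial_t^jf|\le C\sigma^{1-j-i/14}$, also with $D$ in place of $\sigma$. Since $D^{13/14}\le\ell\le(2D)^{1/2}$, it follows that
\begin{equation}\label{eq:a}
|\partial_y^i\partial_t^ja|\le C\sigma^{13-j-i/14},\qquad|\partial_y^i\partial_t^j\log a|\le C\ell^{-i-2j}\quad(i+j\ge1).
\end{equation}
On $\{z\le\tau/2\}$ the last bound improves to $CD^{-j-i/14}$.

Let $\rho_0$ and $\sigma_0=\tau+\rho_0^2$ be the values of $\rho$ and $\sigma$ at $y=0$. For a large fixed $A$, put
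\[
\cU=\{z\le\tau/2\}\cup\{Az\le2\sigma_0\}.
\]
On $\cU$ we have $|y|\le\eps$, $\rho\asymp\rho_0$ and $\sigma\asymp\sigma_0$, and either $z\le\tau/2$ or $\rho\ge4\ell$. We write $S=\cO(v)$ if
\[
|\nabla^l\partial_y^i\partial_t^jS|\le C_{ijl}\,v\,\rho^{-l}(\ell+\rho)^{-i-2j}\quad\text{for all }i,j,l,
\]
and if on $\cU$ the factor $(\ell+\rho)^{-i}$ can be replaced by $\sigma^{-i/14}$. Here $\nabla$ and the norm are those of the fiber metric.

\medskip
\noindent\emph{The metric.} Put
\[
U=\sum_{j=0}^{19}c_jr^{2j}\Box^ja,\qquad c_0=1,\qquad c_j=\frac{c_{j-1}}{4j(j+7)}.
\]
By Lemma \ref{lem:Y}, the tensor $Uk$ is trace-free and divergence-free on $\R\times\cC$, and $L(Uk)=-(U_{rr}+15r^{-1}U_r)k$. Since $a$ has degree $13$ in $t$, \eqref{eq:a} gives
\begin{equation}\label{eq:res}
r^2(\Box+L)(Uk)=c_{19}r^{40}(\Box^{20}a)\,k=\cO(\sigma^{11}).
\end{equation}
We also have $|a|=\ell^2D^{12}$. Hence \eqref{eq:a} and $D^{13/14}\le\ell$ give
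\begin{equation}\label{eq:U}
(U-a)k=\cO\big((\rho/\ell)^2\varrho^{-16}\big)\ \text{ for }\lambda\le\rho\le4\ell,\qquad Uk=\cO(\omega^{14})\ \text{ for }\rho\ge\ell .
\end{equation}
Define
\[
\bar g=\dd y^2+g_a+(1-\chi(\varrho))\Re\big((U-a)k\big)-(1-\chi(\rho/\ell))\,v_a .
\]
For $\rho\ge2\ell$ this is $\dd y^2+g_\cC+\Re(Uk)$.

We close up the fibers at the scale $b=8\eps^7\ge4\ell$. Multiply $U$ by $\chi(r/2b)$, truncate at $r=5b$, and attach a second copy of the truncated $Y$. On this cap use $b^2$ times a fixed metric that extends $g_\cC$, and let $\rho$ be $b$ times a fixed function that is at least $4$ and extends $r/b$. We obtain metrics $\bar g_t$ on a closed manifold $M=S^1\times X$ of dimension $49$. They have uniformly bounded geometry at scale $\rho$, with all space and time derivatives.

\begin{Lemma}\label{lem:error}
The error $E=\partial_t\bar g+2\Ric(\bar g)$ satisfies
\[
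\rho^2E=\cO\big((\rho/\ell)\varrho^{-30}\big)\ \text{ for }\rho\le4\ell,\qquad\rho^2E=\cO(\omega^{28})\ \text{ for }2\ell\le\rho\le2b .
\]
\end{Lemma}

\begin{proof}
For $\varrho\le2$ the metric differs from $\dd y^2+g_a$ by $\cO(\lambda^2/\ell^2)$. Since $g_a$ is Ricci-flat, the remaining terms of $E$ contain a derivative in $y$ or $t$, and so gain a factor $\lambda/\ell$.

For $\varrho\ge2$, expand $E$ around $\dd y^2+g_\cC$. The terms linear in $Uk$ add up to \eqref{eq:res}. For $\rho\ge2\ell$, the other terms of $\rho^2E$ are $\cO(\omega^{28})$ by \eqref{eq:U}, and $\sigma^{11}\le C\omega^{28}$.

For $\rho\le4\ell$, the other terms are $\cO(\varrho^{-32})$. Where $\rho\le\ell$, they cancel if we discard the derivatives in $y$ and $t$ and replace $U$ by $a$, because $\Ric(g_a)=0$ and $Lk=0$. Each of these changes involves an extra factor $\rho/\ell$. Finally, in this region \eqref{eq:scales} gives $\sigma^{11}\le CD^{75/8}\le C(\lambda/\ell)^{30}\le C(\rho/\ell)\varrho^{-30}$.
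\end{proof}

We look for a Ricci--DeTurck flow $g=\bar g+h$. With $W^k=g^{ij}(\Gamma_{ij}^k-\bar\Gamma_{ij}^k)$, put
\[
\cF(h):=\partial_tg+2\Ric(g)-\mathcal L_Wg=E+\cP h+\cQ(h),\qquad\cP=\partial_t+L_{\bar g}.
\]
Let $|\cdot|_\alpha$ be the scale-invariant parabolic H\"older norm, with $\alpha=1/2$, on the backward parabolic neighborhood of size $c\rho$ of a point, intersected with $\{t\ge-T\}$. Put
\[
|h|_2=|h|_\alpha+\rho|\bar\nabla h|_\alpha+\rho^2|\bar\nabla^2h|_\alpha .
\]
The remainder $\cQ$ contains no time derivatives. For small $|h|_2$ and $|h'|_2$ it satisfies
\begin{equation}\label{eq:Q}
\rho^2|\cQ(h)-\cQ(h')|_\alpha\le C(|h|_2+|h'|_2)\,|h-h'|_2 .
\end{equation}

\begin{Lemma}\label{lem:h0}
If $T(\eta)$ is small enough, there is a smooth $h^0$ with
\[
|h^0|_2=o(1),\qquad\rho^2|\cF(h^0)|_\alpha\le C\omega^{26}.
\]
On $\cU$, the same bounds hold for $\sigma^{i/14}\partial_y^ih^0$ and $\sigma^{i/14}\partial_y^i\cF(h^0)$ for $i\le310$.
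\end{Lemma}

\begin{proof}
Suppose that $h=\cO((\rho/\ell)\varrho^{-30})$ is supported in $\{\rho\le2\ell\}$, and that
\begin{equation}\label{eq:ind}
\rho^2\cF(h)=\cO\big((\rho/\ell)^j\varrho^{-30}\big)=\cO\big((\lambda/\ell)^j\varrho^{j-30}\big)\quad\text{for }\rho\le4\ell .
\end{equation}
By Lemma \ref{lem:error}, this holds with $h=0$ and $j=1$.

If $j\le3$, use Lemma \ref{lem:gap}(b) to solve $L_{g_a}h'=-\chi(\rho/\ell)\cF(h)$ on each fiber $(Y,g_a)$. Differentiating this equation in $y$ and $t$ shows that $h'=\cO((\lambda/\ell)^j\varrho^{j-30})$ for $\rho\le4\ell$. Replace $h$ by $h+\chi(\rho/\ell)h'$. For $\rho\le\ell$ the new error is
\[
(\cP-L_{g_a})h'+\cQ(h+h')-\cQ(h).
\]
Every term here gains a factor $\rho/\ell$: through a derivative in $y$ or $t$, through $\bar g-\dd y^2-g_a$, or through $h$ or $h'$. For $\ell\le\rho\le4\ell$ no gain is needed. So \eqref{eq:ind} holds with $j+1$.

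After three steps, the right side of \eqref{eq:ind} is $\cO(\mu^{-7/4}\varrho^{-26})$. This is $\cO(\omega^{26})$, since $\omega\asymp\mu^{-1/16}\varrho^{-1}$ for $\rho\le4\ell$. Thus $\rho^2\cF(h)=\cO(\omega^{26})$ for $\rho\le2b$.

On $\{\rho\ge b\}$ we have $h=0$, and $\bar g$ is smooth up to $t=0$. Put
\[
h^0=h-t\,(1-\chi(\rho/b))\,E|_{t=0}.
\]
For fixed $\eta$, the added term and the difference $\cF(h^0)-\chi(\rho/b)\cF(h)$ tend to zero as $T\to0$, in $|\cdot|_\alpha$ and together with any number of space derivatives. Choose $T$ accordingly.
\end{proof}

\subsection{Solving the linearized equation}

On $M\times[-T,0)$ put $d^2=\hat y^2+\tau+\rho^2$. This is the parabolic distance to the point where the singularity forms. Define
\[
\|h\|_{\beta,\delta}=\sup d^{-\beta}\rho^\delta\big(|h|_2+\rho^2|\partial_th|_\alpha\big),\qquad\|S\|'_{\beta,\delta}=\sup d^{-\beta}\rho^{\delta+2}|S|_\alpha .
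\]
We also need the operator $\cP_0$ obtained from $\cP$ by replacing $\bar g$ with the product of $\dd y^2$ and the fiber metric at $y=0$. It acts on tensors independent of $y$. For it, $\rho$ and $d$ are replaced by $\rho_0$ and $\sigma_0^{1/2}$. The next two lemmas hold for $\cP_0$ as well, with the same proofs.

\begin{Lemma}\label{lem:forward}
Let $24<\delta<26$. For large $\eta$, the solution of $\cP h=S$ with $h(\cdot,-T)=0$ satisfies $\|h\|_{0,\delta}\le C\|S\|'_{0,\delta}$.
\end{Lemma}

\begin{proof}
By the Schauder estimates it suffices to bound $\rho^\delta|h|$ on each interval $[-T,t']$ with $t'<0$. Suppose that this fails along a sequence $\eta_i\to\infty$. Then we find solutions $h_i$ with $\|S_i\|'_{0,\delta}\to0$, such that $\rho^\delta|h_i|\le1$ up to a time $t_i$, with equality at a point $(x_i,t_i)$. Let $\rho_i$ and $\lambda_i$ be the values of $\rho$ and $\lambda$ there.

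The Schauder estimates give $|\partial_th_i|\le C\rho^{-\delta-2}$. Since $h_i$ vanishes initially, $t_i+T\ge c\rho_i^2$. In particular $\rho_i^2\le C\eps^{15}\ll b^2$, so the cap is not seen at scale $\rho_i$.

Rescale parabolically by $\rho_i$. We have $|\partial_y\lambda|+|\partial_t\lambda^2|=o(1)$ by \eqref{eq:a}. If $\rho_i/\lambda_i$ stays bounded, the backgrounds subconverge to the static flow $\R\times Y$, up to scaling, because $\lambda/\ell=o(1)$. If $\rho_i/\lambda_i\to\infty$, they converge to $\R\times\cC$, by \eqref{eq:U} and $\omega=o(1)$. The tensors $\rho_i^\delta h_i$ subconverge to a nonzero solution of $\Box h+Lh=0$. It is either ancient, or it vanishes at its initial time and extends by zero to an ancient solution. This contradicts Lemma \ref{lem:model}(a).
\end{proof}

To obtain solutions that vanish to high order at the singular point, we give up the initial condition.

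\begin{Lemma}\label{lem:onto}
Let $24<\delta<26$ and $\beta>0$, with $\beta-\delta\notin\mathcal I$. For large $\eta$, every $S$ with $\|S\|'_{\beta,\delta}<\infty$ can be written as $S=\cP u$ with $\|u\|_{\beta,\delta}\le C\|S\|'_{\beta,\delta}$.
\end{Lemma}

\begin{proof}
We first prove the following claim. There are $C_1,c>0$ such that, for every small $\theta$ and all $\eta\ge\eta(\theta)$, the following holds. If $S$ is supported in $\{R/2\le d\le2R\}$ and $\|S\|'_{\beta,\delta}\le1$, then there is $u$ supported in $\{\theta R\le d\le2R/\theta\}$ with
\begin{equation}\label{eq:claim}
\|u\|_{\beta,\delta}\le C_\theta,\qquad\|\cP u-S\|'_{\beta,\delta}\le C_1\theta^c .
\end{equation}

Fix $\theta$ and consider sequences $\eta_i\to\infty$, $R_i$ and $S_i$. It suffices to obtain \eqref{eq:claim} along a subsequence, with constants independent of the sequences. Rescale so that $R_i=1$, keeping the normalization of $S_i$. Let $h_i$ be the solution of $\cP h_i=S_i$ with zero initial data. By Lemma \ref{lem:forward}, $\|h_i\|_{0,\delta}\le C$.

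Put $\chi_\theta=\chi(\theta d)(1-\chi(d/\theta))$. The commutator $[\cP,\chi_\theta]$ has first order and is supported where $d\asymp\theta$ or $d\asymp\theta^{-1}$. It satisfies
\begin{equation}\label{eq:comm}
\rho^2\big|[\cP,\chi_\theta]v\big|_\alpha\le C\,\frac\rho d\,\big(|v|_\alpha+\rho|\bar\nabla v|_\alpha\big).
\end{equation}
Thus, for $\|\cdot\|_{0,\delta}$-bounded $v$, the region $\{\rho\le2\kappa\}$ contributes at most $C_\theta\kappa$ to the norm of the commutator. We will take $\kappa$ small depending on $\theta$.

Suppose first that the length of the rescaled time interval tends to zero. On $\{\rho\ge\kappa\}$, the bound on $\partial_th_i$ and interpolation show that $\rho^\delta(|h_i|_\alpha+\rho|\bar\nabla h_i|_\alpha)\to0$. So $u=\chi_\theta h_i$ satisfies \eqref{eq:claim}.

Otherwise we may assume $R_i^2\le C'T\ll b^2$ before rescaling, for some $C'$. On bounded sets of the rescaled flow we have $\lambda\to0$, since $\lambda\le CD^{13/16}$. So the backgrounds converge to $\R\times\cC$. On $\{d<1/2\}$, the $h_i$ subconverge away from the axis to a solution $h$ of $\Box h+Lh=0$ with $|h|\le Cr^{-\delta}$. We extend it by zero to earlier times if necessary. Let $p$ be given by Lemma \ref{lem:model}(b), and put
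\[
p_\kappa=(1-\chi(\rho/\kappa))\,p,\qquad u=\chi_\theta(h_i-p_\kappa).
\]
Then $\|u\|_{\beta,\delta}\le C_\theta$, and
\[
\cP u-S_i=[\cP,\chi_\theta](h_i-p_\kappa)-\chi_\theta\cP p_\kappa .
\]
The last term has norm at most $C_\theta\kappa^{\delta-16}+o(1)$, because $p$ solves the limit equation and is $O(r^{-16})$ near the axis. Where $d\asymp\theta^{-1}$, the commutator has norm at most $C\theta^\beta+C\theta^c$, by the bounds on $h_i$ and $p$. Where $d\asymp\theta$ and $\rho\ge2\kappa$, it has norm at most $C\theta^c+o(1)$, by the bound on $h-p$. The remaining region contributes $C_\theta\kappa$. This proves the claim.

For general $S$, use a partition of unity in $\log d$ to split $S$ into dyadic pieces, and add up the corresponding tensors $u$. At most $C|\log\theta|$ of them overlap. If $\theta$ is fixed small enough, the sum satisfies
\[
\|u\|_{\beta,\delta}\le C\|S\|'_{\beta,\delta},\qquad\|\cP u-S\|'_{\beta,\delta}\le\tfrac12\|S\|'_{\beta,\delta}.
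\]
Repeating this with the remainder and summing the geometric series proves the lemma.
\end{proof}

We will combine Lemma \ref{lem:onto} with Graves' iteration \cite{Gr50}. Let $P$ be a bounded operator between Banach spaces such that $Pu=S$ always has a solution with $\|u\|\le K\|S\|$. Let $\mathcal R$ be $(2K)^{-1}$-Lipschitz on the unit ball, with $\|\mathcal R(0)\|\le(2K)^{-1}$. Then $Ph+\mathcal R(h)=0$ has a solution in the unit ball. Indeed, start with $h_0=0$ and set $h_{j+1}=h_j+u_j$, where $Pu_j=-Ph_j-\mathcal R(h_j)$. Then $\|u_j\|\le2^{-j-1}$.

\subsection{Improving the approximation near \texorpdfstring{$y=0$}{y=0}}

Along the curve $z=\tau$ the size of the fiber core is comparable to $d^{12}$. So we want to solve the equation with the weight $(d^{12}/\rho)^\delta$. The bound $\omega^{26}$ is good enough for this where $\sigma\le Cz$, but not near $y=0$. We therefore remove the Taylor coefficients of the error in $y$.

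Fix $\delta\in(24,25)$ with $11\delta\notin\mathcal I$. Fix $\delta'\in(25,26)$ with $(5\delta'-i)/7\notin\mathcal I$ for $0\le i\le300$.

\begin{Lemma}\label{lem:h1}
For large $\eta$ there is $h^1$ with $|h^1|_2\le C\omega^{\delta'}$ and $\|\cF(h^0+h^1)\|'_{12\delta,\delta}=o(1)$.
\end{Lemma}

\begin{proof}
We look for $h=\sum_{i=0}^{300}y^ih_i$, with $h_i$ independent of $y$, such that
\begin{equation}\label{eq:jets}
\tfrac1{i!}\,\partial_y^i\cF(h^0+h)\big|_{y=0}=0,\qquad0\le i\le300 .
\end{equation}
We measure $h_i$, and the $i$th equation, in the norms for $\cP_0$ with exponents $(\beta_i,\delta')$, where $\beta_i=(12\delta'-i)/7>0$. The corresponding weight is $\omega^{\delta'}\sigma^{-i/14}$ at $y=0$. By the choice of $\delta'$, Lemma \ref{lem:onto} applies to each of these spaces.

Write the $i$th equation as $\cP_0h_i+\mathcal R_i(h_0,\dots,h_{300})=0$. By Lemma \ref{lem:h0}, $\|\mathcal R_i(0)\|\le C\sup\omega^{26-\delta'}=o(1)$. At $y=0$, each $y$-derivative of $\bar g$, $h^0$ or $h$ costs a factor $\sigma^{-1/14}$. The remaining terms of $\mathcal R_i$ are of three kinds.
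\begin{itemize}
\item Terms from the part of $\cP$ that involves no derivative in $y$. This part equals $\cP_0$ at $y=0$. So these terms are linear in $h_0,\dots,h_{i-1}$, and have bounded operator norm.
\item Terms from the part of $\cP$ in which $h$ or $\bar g$ is differentiated in $y$. These carry the extra factor $\rho\,\sigma^{-1/14}\le\sigma^{3/7}=o(1)$.
\item Terms from $\cQ(h^0+h)-\cQ(h^0)$. These carry an extra factor $o(1)$, coming from $h^0$ or from $\omega^{\delta'}$.
\end{itemize}
Hence, on bounded sets,
\[
\|\mathcal R_i(h)-\mathcal R_i(h')\|\le C\sum_{j<i}\|h_j-h_j'\|+o(1)\sum_j\|h_j-h_j'\| .
\]
Use the norm $\sum B^{-i}\|h_i\|$, and the analogous norm for the equations. If we fix $B$ large and then take $\eta$ large, the map $(\mathcal R_i)$ has an arbitrarily small Lipschitz constant on the unit ball. Graves' iteration solves \eqref{eq:jets}.

On $\cU$ we have $|y|\le C\sigma^{1/14}$. So $\sigma^{i/14}|\partial_y^ih|_2\le C\omega^{\delta'}$ for all $i$, and
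\[
\rho^2\sigma^{i/14}|\partial_y^i\cF(h^0+h)|_\alpha\le C\omega^{\delta'}\qquad(i\le301).
\]
Note that $d\le C\sigma^{1/14}$ and $12\delta<301$. By \eqref{eq:jets} and Taylor's formula, on $\cU$,
\[
\rho^2|\cF(h^0+h)|_\alpha\le C\Big(\frac d{\sigma^{1/14}}\Big)^{301}\omega^{\delta'}\le C\,\omega^{\delta'-\delta}\Big(\frac{d^{12}}\rho\Big)^{\delta}.
\]

Put $h^1=\chi(Az/\sigma_0)h$. Where $Az\le\sigma_0$, the last estimate applies to $h^1$. Elsewhere $\sigma\le Cz\le Cd^{14}$, so that $\omega\le Cd^{12}/\rho$. There it suffices to use $\rho^2|\cF(h^0+h^1)|_\alpha\le C\omega^{\delta'}$. Since $\omega^{\delta'-\delta}=o(1)$, the lemma follows.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to treat $n=49$, since we may then take products with flat tori.

\emph{Existence.} Write $\cF(h^0+h^1+h)=\cP h+\mathcal R(h)$, and use the norms with exponents $(12\delta,\delta)$. Their weight satisfies $(d^{12}/\rho)^\delta\le C\omega^\delta=o(1)$. By Lemma \ref{lem:h1} and \eqref{eq:Q}, the norm of $\mathcal R(0)$ and the Lipschitz constant of $\mathcal R$ on the unit ball are $o(1)$. Lemma \ref{lem:onto} and Graves' iteration give a Ricci--DeTurck flow
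\[
g=\bar g+h^0+h^1+h\quad\text{on }M\times[-T,0),\qquad|g-\bar g|_2=o(1).
\]
It is smooth for $t>-T$, with interior estimates at scale $\rho$. Pulling back by the flow of $-W$ gives a Ricci flow on $[-T/2,0)$ whose time slices are isometric to those of $g$. We shift time at the end to match the statement of the theorem.

Where $\varrho$ is bounded, $\bar g$ is $o(1)$-close to $\dd y^2+g_a$ at scale $\lambda$, and $g_Y$ is not flat. So for large $\eta$,
\begin{equation}\label{eq:curv}
|{\Rm}_g|\le C\rho^{-2}\le C\lambda^{-2},\qquad\max_{\{y\}\times\{\varrho\le C\}}|{\Rm}_g|\ge c\lambda^{-2}\quad\text{for all }(y,t).
\end{equation}
We now fix $\eta$ and allow constants to depend on it.

\emph{The blow-up rate.} By \eqref{eq:scales}, $\lambda\ge\tau^{6/7}$ everywhere. At a point with $z=\tau$ we have $\lambda^{16}=2^{12}\eta\,\tau^{96/7}$. So $\min_y\lambda\asymp\tau^{6/7}$, and (1) follows from \eqref{eq:curv}.

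\emph{The blow-up limits.} Let $(x_i,t_i)$ be as in (2), regarded as points of the Ricci--DeTurck flow. Let $y_i$ be the $S^1$-coordinate of $x_i$, and put $\tau_i=-t_i$ and $s_i=\tau_i^{6/7}$. Then $Q_i\asymp s_i^{-2}$. By \eqref{eq:curv}, $\lambda\asymp\rho\asymp s_i$ at $(x_i,t_i)$. Since $\lambda^{16}\ge\tau^{12}|w|$, this implies
\[
|z(y_i)-\tau_i|\le|w|\le Cs_i^2 .
\]
After passing to a subsequence, $(z(y_i)-\tau_i)/s_i^2\to t_0\in\R$.

Introduce coordinates $y=y_i+s_iy'$ and $t=t_i+s_i^2t'$. As $s_i^2\ll\tau_i$, the variable $t'$ exhausts $\R$. For bounded $y'$,
\[
|z(y)-z(y_i)|\le C\tau_i^{13/14}s_i=C\tau_i^{1/14}s_i^2 .
\]
Therefore $D/\tau_i\to2$ and $w/s_i^2\to t'+t_0+\ii\eta$, locally uniformly in $(y',t')$. Consequently
\[
\lambda/s_i\to\lambda_\infty(t'):=2^{3/4}\,|t'+t_0+\ii\eta|^{1/16},
\]
which does not depend on $y'$.

Pull back the fibers by the fixed diffeomorphism $\phi_{\log s_i}$ and rescale by $s_i$. The backgrounds and the flows $g$ subconverge smoothly on compact subsets of $\R\times Y\times\R$, and the base points stay bounded. The limit metrics are uniformly equivalent to $\dd y'^2+g_Y$ on bounded time intervals, so they are complete. The DeTurck fields satisfy $|W|\le C/\rho$, so they are bounded on bounded time intervals. Hence the associated Ricci flows converge as well. By \eqref{eq:curv}, the limit satisfies
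\[
\sup|{\Rm}|(\cdot,t')\asymp\lambda_\infty(t')^{-2}\asymp(1+|t'|)^{-1/8}.
\]
Since $Q_is_i^2$ subconverges to a positive number, this proves (2).

\emph{The limits are not self-similar.} Put $K(t)=\sup|{\Rm}_{g^\infty_t}|$. Suppose that $g^\infty_{t_2}$ is isometric to $\kappa g^\infty_{t_1}$ with $t_1<t_2$ and $\kappa>0$. By uniqueness of complete flows with bounded curvature \cite{CZ06},
\[
K(t_2+\kappa s)=\kappa^{-1}K(t_1+s)\quad\text{for all }s\ge0 .
\]
If $\kappa=1$, then $K$ is eventually periodic. If $\kappa<1$, then $K$ is unbounded. If $\kappa>1$, then $K(t)=O(1/t)$ as $t\to\infty$. Each case contradicts \eqref{eq:decay}. Finally, Hamilton's base points satisfy the hypothesis of (2) with $c=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:volume}]
As in \cite{BCMZ21}, we pack balls around $H_n$-centers. The soliton equation is replaced by a connectedness argument. We use results of \cite{Bam20}, which hold for complete flows with bounded curvature by \cite[\S3]{CMZ21}. Note that $R\ge0$, since the flow is ancient. Constants depend only on $n$ and $\Lambda$.

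Fix a large $t$. For $x\in M$, let $(z_x,0)$ be an $H_n$-center of $(x,t)$. By \cite[Theorem 6.2]{Bam20},
\begin{equation}\label{eq:ball}
\big|B_{g_0}(z_x,\sqrt{2H_nt})\big|_{g_0}\ge c\,t^{n/2}.
\end{equation}
Since $t$ is arbitrary, $M$ is noncompact. Perelman's lower bound for the heat kernel \cite[\S9]{Per02}, applied to the constant curve at $x$, and the Gaussian upper bound \cite[Theorem 7.2]{Bam20} give
\[
c\,t^{-n/2}e^{-Ct}\le K(x,t;x,0)\le Ct^{-n/2}\exp\big(-d_{g_0}^2(x,z_x)/9t\big).
\]
Thus $d_{g_0}(x,z_x)\le C_1t$ for all $x$. The monotonicity of the $W_1$-distance between conjugate heat kernels \cite[\S2]{Bam20} gives
\[
d_{g_0}(z_x,z_{x'})\le d_{g_t}(x,x')+2\sqrt{H_nt}.
\]

Let $x$ move from $o$ to infinity in steps of $g_t$-length at most $\sqrt t$. Then $d_{g_0}(o,z_x)$ starts below $C_1t$, tends to infinity, and changes by at most $C\sqrt t$ at each step. So $B_{g_0}(o,3C_1t)$ contains at least $c\sqrt t$ disjoint balls as in \eqref{eq:ball}. Its volume is therefore at least $c\,t^{\frac{n+1}{2}}$. Take $t=r/(3C_1)$.
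\end{proof}

\end{document}
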